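\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\title{A gap at the Moore bound for diameter two and girth five}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\tr}{\operatorname{tr}}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}

\begin{document}
\maketitle

\begin{abstract}
The Hoffman--Singleton theorem shows that the Moore bound $d^2+1$ for diameter two and girth five is attained for at most four degrees $d$.
We prove three stability versions of this theorem.
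For almost all $d$, every $d$-regular graph of girth five has at least $d^2+d^{1/3-o(1)}$ vertices.
For every $d$, a vertex-transitive graph of diameter two or girth five that is not a Moore graph misses the bound by more than $d^{1/4}/15$.
Finally, only finitely many graphs miss the bound by exactly two, which proves a conjecture of Miller, Nguyen and Pineda-Villavicencio for all large degrees.
The first two results come from a trace formula for the signature of $2A+I$, where $A$ is the adjacency matrix, and the third from traces on cyclotomic eigenspaces.
As a further application, if the missing Moore graph does not exist, then every $57$-regular graph of girth five has at least $3260$ vertices.
\end{abstract}

\section{Introduction}

A graph of maximum degree $d$ and diameter two has at most $d^2+1$ vertices, and a $d$-regular graph of girth at least five has at least $d^2+1$.
Hoffman and Singleton \cite{HS} proved that equality, for $d\ge2$, forces
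\[
 d\in\{2,3,7,57\}.
\]
Whether degree $57$ occurs is unknown.
Higman showed that this missing Moore graph cannot be vertex-transitive \cite[Theorem 3.13]{Cameron}, and Ma\v{c}aj--\v{S}ir\'a\v{n} bounded the order of its automorphism group \cite{MacajSiran}.
Ishida \cite{Ishida} recently excluded involutions by identifying a trace with the rank of a matrix.

The larger question, in the degree--diameter problem \cite{MillerSiran} and in the cage problem \cite{ExooJajcay}, is by how much the bound must be missed.
The shortfall in diameter two is called the \emph{defect}, and the surplus in girth five the \emph{excess}.
For $d\ge3$, excess one was ruled out by Brown \cite{Brown} and defect one by Erd\H{o}s--Fajtlowicz--Hoffman \cite{EFH}.
These have remained the best bounds valid for all large $d$.
Excess two has been excluded for $5\le d\le11$ \cite{ErohSchwenk}, and for odd $d$ not of the form $k^2+k-1$ or $k^2+k+3$ \cite{Kovacs}.
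Miller--Nguyen--Pineda-Villavicencio \cite{MNP} excluded defect two for infinitely many degrees and conjectured that it never occurs for $d\ge6$.
Conde--Gimbert \cite{CondeGimbert} verified the conjecture for $d\le50$.
For related spectral work at other girths see \cite{AHL,BannaiIto,Garbe}.

To our knowledge, no lower bound on the excess in girth five was known that tends to infinity along any sequence of degrees.
Our first result gives one for almost all degrees.
Let $n(d,5)$ be the least order of a $d$-regular graph of girth at least five.

\begin{theorem}\label{thm:girth}
For $E,X\ge1$, the number of degrees $d\le X$ with $n(d,5)\le d^2+1+E$ is
\[
 O\bigl(E^{3/2}X^{1/2}+X^{5/6}\bigr).
\]
Hence, for any function $\psi(d)\to\infty$, the inequality
\[
 n(d,5)\ge d^2+\frac{d^{1/3}}{\psi(d)}
\]
holds for all $d$ outside a set of density zero.
\end{theorem}

For vertex-transitive graphs there are no exceptional degrees, and diameter two is covered as well.

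\begin{theorem}\label{thm:transitive}
Let $\Gamma$ be a vertex-transitive graph of degree $d\ge3$ on $n$ vertices, with diameter two or with girth at least five.
Then either $n=d^2+1$ or
\[
 \bigl|n-(d^2+1)\bigr|>\frac{d^{1/4}}{15}.
\]
\end{theorem}

By the theorems of Hoffman--Singleton and Higman, the first alternative occurs only for $d=3$ and $d=7$.
Earlier results on unbounded excess and defect of vertex-transitive graphs keep the degree fixed and let the girth or the diameter grow \cite{Biggs,EJMS}.
In the opposite direction, \v{S}iagiov\'a--\v{S}ir\'a\v{n} \cite{SiagiovaSiran} constructed Cayley graphs of diameter two and defect $O(d^{3/2})$ for infinitely many $d$.

Our third result needs no symmetry and holds for all large degrees.

\begin{theorem}\label{thm:two}
Let $d\ge10^9$.
There is no graph of maximum degree $d$ and diameter two on $d^2-1$ vertices, and there is no $d$-regular graph of girth at least five on $d^2+3$ vertices.
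\end{theorem}

In particular, the conjecture of \cite{MNP} has at most finitely many counterexamples.
We have not tried to optimize the threshold.

The arguments of Hoffman--Singleton, Higman and Ishida all compute an integer as a trace.
A graph that only comes close to the Moore bound may have arbitrarily many distinct eigenvalues, and their multiplicities are not determined.
However, the non-principal eigenvalues lie in two short intervals, and the number in each interval is still an integer.
The difference $t$ between these two numbers is given by a convergent series
\[
 t\sqrt D=\sum_{j\ge0}\binom{2j}{j}\Bigl(\frac{\mp1}{D}\Bigr)^{j}\Bigl(\tr\bigl((2A+I)C^j\bigr)-(2d+1)\delta^j\Bigr),
 \qquad D=4d-3.
\]
Here $\delta$ is the defect or excess, and the matrix $C$ records the pairs of vertices at which the Moore property fails (Proposition \ref{prop:trace}).
In girth five the series determines $t$ up to a small error, and Theorem \ref{thm:girth} follows by equidistribution (Section \ref{sec:girth}).
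For a vertex-transitive graph, squaring the series produces an odd integer of size $O(\delta^4/d)$, which gives Theorem \ref{thm:transitive} (Section \ref{sec:transitive}).
When $\delta=2$, the matrix $C$ describes a union of cycles, and rotation along these cycles behaves enough like an automorphism for a character argument to work (Section \ref{sec:two}).
Section \ref{sec:applications} contains further applications.

These results do not decide whether the missing Moore graph exists.
They also leave open whether the excess tends to infinity along all degrees, whether the defect of arbitrary graphs of diameter two is unbounded, and the range $50<d<10^9$ of the conjecture of \cite{MNP}.

\section{Known facts on near-Moore graphs}\label{sec:known}

\subsection{Defect and excess}

Throughout, $\Gamma$ is a finite simple $d$-regular graph with $d\ge3$, vertex set $V$ and order $n$.
We assume that $\Gamma$ has diameter two, in which case we put $\eps=1$, or girth at least five, in which case we put $\eps=-1$.
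The \emph{gap} $\delta\ge0$ is defined by
\[
 n=d^2+1-\eps\delta.
\]
Regularity is automatic for small defect.
Indeed, a graph of diameter two and maximum degree $d$ with a vertex of smaller degree has at most $d^2-d+1$ vertices.

Let $A$ be the adjacency matrix, $J$ the all-one matrix and $\one$ the all-one vector.
Define $C$ by
\begin{equation}\label{eq:C}
 A^2+A=(d-1)I+J+\eps C.
\end{equation}
For $u\ne v$, the number of paths of length at most two from $u$ to $v$ is $1+\eps C_{uv}$.
Thus $C$ is a symmetric matrix of non-negative integers, with zero diagonal and all row sums equal to $\delta$.
When $\eps=-1$, it is the $0/1$ matrix of the relation ``distance at least three''.
By \eqref{eq:C}, $C$ commutes with $A$.

\subsection{Spectrum}

Put
\[
 Y=2A+I,\qquad D=4d-3.
\]
Then $Y\one=(2d+1)\one$, and \eqref{eq:C} gives
\begin{equation}\label{eq:Y}
 Y^2=DI+4\eps C\qquad\text{on }\one^\perp.
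\end{equation}
The eigenvalues of $C$ lie in $[-\delta,\delta]$.
Hence the eigenvalues of $A$ on $\one^\perp$ have absolute value at most $\lambda=\frac12(1+\sqrt{D+4\delta})$.
Let $U\subseteq V$ be non-empty, and let $k_U$ be the average degree of the subgraph induced on $U$.
Splitting the characteristic vector of $U$ along $\one$ and $\one^\perp$ gives the standard estimate
\begin{equation}\label{eq:mixing}
 \Bigl|k_U-\frac{d|U|}{n}\Bigr|\le\lambda.
\end{equation}

\section{A trace formula for the signature}\label{sec:trace}

Suppose that $4\delta<D$.
By \eqref{eq:Y}, $Y$ is then invertible on $\one^\perp$.
Let $t$ be its signature there, that is, the number of positive eigenvalues minus the number of negative ones.
Thus
\begin{equation}\label{eq:parity}
 t\in\Z,\qquad t\equiv n-1\pmod2.
\end{equation}

\begin{proposition}\label{prop:trace}
If $4\delta<D$, then
\[
 t\sqrt D=\sum_{j\ge0}\binom{2j}{j}\Bigl(\frac{-\eps}{D}\Bigr)^{j}\Bigl(\tr(YC^j)-(2d+1)\delta^j\Bigr).
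\]
Equivalently,
\begin{equation}\label{eq:trace}
 t=\frac{n}{\sqrt D}-\frac{2d+1}{\sqrt{D+4\eps\delta}}
 +\sum_{j\ge1}\binom{2j}{j}\frac{(-\eps)^j\tr(YC^j)}{D^{j+1/2}}.
\end{equation}
\end{proposition}

\begin{proof}
Choose a basis of $\one^\perp$ consisting of common eigenvectors of $Y$ and $C$.
If one of them has eigenvalues $y$ and $\gamma$ respectively, then $y^2=D+4\eps\gamma$.
Since $(1-4z)^{-1/2}=\sum_j\binom{2j}{j}z^j$ for $|z|<1/4$, we obtain
\[
 \operatorname{sign}(y)\sqrt D=y\Bigl(1+\frac{4\eps\gamma}{D}\Bigr)^{-1/2}
 =\sum_{j\ge0}\binom{2j}{j}\Bigl(\frac{-\eps}{D}\Bigr)^jy\gamma^j.
\]
Now sum over the basis.
The sum of the numbers $y\gamma^j$ is $\tr(YC^j)$ minus the contribution $(2d+1)\delta^j$ of $\one$.
This proves the first formula.
The second follows by summing the terms that involve $2d+1$ and using $\tr Y=n$.
\end{proof}

The entries of $Y$ lie in $\{0,1,2\}$, and $C^j$ is non-negative with column sums $\delta^j$.
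Therefore
\begin{equation}\label{eq:diag}
 0\le(YC^j)_{uu}\le2\delta^j\qquad(u\in V,\ j\ge0).
\end{equation}
For $\delta=0$, formula \eqref{eq:trace} says that
\[
 \xi(d)=\frac{d^2-2d}{\sqrt{4d-3}}
\]
is an integer, which is the condition of Hoffman and Singleton.
We write $\|x\|$ for the distance from a real number $x$ to the nearest integer.

\section{The excess in girth five}\label{sec:girth}

In this section $\eps=-1$, so all terms of the series in \eqref{eq:trace} are non-negative.
Put
\[
 \Phi=\frac{n}{\sqrt D}-\frac{2d+1}{\sqrt{D-4\delta}}.
\]

\begin{proposition}\label{prop:window}
If $\Gamma$ has girth at least five and $4\delta<D$, then
\[
 \frac{6n\delta}{D^{5/2}}\le t-\Phi\le\frac{12n\delta(1+\sqrt\delta)}{D^{3/2}(D-4\delta)}.
\]
\end{proposition}

\begin{proof}
We may assume $\delta\ge1$.
Adjacent vertices are not at distance three or more, so $\tr(YC)=0$.
Moreover $\tr(YC^2)\ge\tr(C^2)=n\delta$.
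The lower bound now follows from \eqref{eq:trace}.

For the upper bound, let $C(u)$ be the set of the $\delta$ vertices at distance at least three from $u$.
For $u,v\in V$ we have
\[
 (CYC)_{uv}=|C(u)\cap C(v)|+2z,
\]
where $z$ is the number of pairs $(x,x')\in C(u)\times C(v)$ with $x\sim x'$.
Let $z_x$ be the number of neighbours of $x\in C(u)$ in $C(v)$.
Two distinct vertices have at most one common neighbour, so
\[
 \frac{z^2}{\delta}-z\le\sum_{x\in C(u)}z_x(z_x-1)\le\delta(\delta-1).
\]
This gives $z\le\delta(\frac12+\sqrt\delta)$.
Hence every entry of $CYC$ is at most $K=2\delta(1+\sqrt\delta)$.
For $j\ge2$ the entries of $C^{j-2}$ are non-negative with sum $n\delta^{j-2}$, and so
\[
 \tr(YC^j)=\tr(CYC\cdot C^{j-2})\le Kn\delta^{j-2}.
\]
Since $\binom{2j}{j}\le6\cdot4^{j-2}$ for $j\ge2$, the series in \eqref{eq:trace} is at most
\[
 \frac{6Kn}{D^{5/2}}\sum_{i\ge0}\Bigl(\frac{4\delta}{D}\Bigr)^i=\frac{6Kn}{D^{3/2}(D-4\delta)}.\qedhere
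\]
\end{proof}

\begin{corollary}\label{cor:distance}
There is an absolute constant $c_0$ such that, if $\Gamma$ has girth at least five and $\delta\le d/2$, then
\[
 \|\xi(d)\|\le c_0\,\frac{\delta^{3/2}}{\sqrt d}.
\]
\end{corollary}

\begin{proof}
We have $4\delta\le2D/3$, and
\[
 \Phi-\xi(d)=\frac{\delta}{\sqrt D}-(2d+1)\Bigl(\frac1{\sqrt{D-4\delta}}-\frac1{\sqrt D}\Bigr)=O\Bigl(\frac{\delta}{\sqrt d}\Bigr).
\]
Proposition \ref{prop:window} gives $t-\Phi=O(\delta^{3/2}/\sqrt d)$, and $t$ is an integer.
\end{proof}

It remains to show that $\xi(d)$ is rarely close to an integer.
Write $e(x)=\exp(2\pi ix)$.
We use two classical estimates.

The first is van der Corput's estimate \cite[Theorem 2.2]{GrahamKolesnik}.
If $f$ is a real $C^2$ function on an interval of length $Z\ge1$ and $\mu\le|f''|\le a\mu$ there, then the sum of $e(f(m))$ over the integers $m$ in the interval is $O(aZ\mu^{1/2}+\mu^{-1/2})$.

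The second is the Erd\H{o}s--Tur\'an inequality \cite[Chapter 2, Theorem 2.5]{KN}.
For real numbers $x_1,\dots,x_M$, an interval $I\subseteq\mathbb R/\Z$ and an integer $H\ge1$,
\[
 \#\{i:x_i\in I\}=M|I|+O\Bigl(\frac MH+\sum_{h=1}^H\frac1h\Bigl|\sum_{i=1}^Me(hx_i)\Bigr|\Bigr).
\]

\begin{lemma}\label{lem:equi}
For $Z\ge2$ and $\rho>0$, the number of integers $d\in(Z,2Z]$ with $\|\xi(d)\|\le\rho$ is $O(\rho Z+Z^{5/6})$.
\end{lemma}

\begin{proof}
We may assume that $Z$ is large and $\rho<1/2$.
Since $\xi''(x)=\frac38x^{-1/2}(1+O(1/x))$, van der Corput's estimate gives
\[
 \sum_{Z<d\le2Z}e(h\xi(d))=O(h^{1/2}Z^{3/4})\qquad(h\ge1).
\]
By the Erd\H{o}s--Tur\'an inequality, the required number is $O(\rho Z+Z/H+H^{1/2}Z^{3/4})$.
Take $H=\lceil Z^{1/6}\rceil$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:girth}]
The degrees $d\le\min(X,2E+4)$ number $O(E)$, which is within the stated bound.
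Suppose that $d>2E+4$, that $d\in(Z,2Z]$, and that $n(d,5)\le d^2+1+E$.
Corollary \ref{cor:distance} gives $\|\xi(d)\|\le c_0E^{3/2}Z^{-1/2}$.
By Lemma \ref{lem:equi} there are $O(E^{3/2}Z^{1/2}+Z^{5/6})$ such degrees.
Summing over $Z=X/2,X/4,\dots$ proves the first assertion.

Taking $E=aX^{1/3}$ shows that, for each fixed $a>0$, the set of $d$ with $n(d,5)\le d^2+ad^{1/3}$ has upper density $O(a^{3/2})$.
Letting $a$ tend to zero proves the second assertion.
\end{proof}

\section{No vertex-transitive graphs near the bound}\label{sec:transitive}

In this section we prove Theorem \ref{thm:transitive}.
Let $\Gamma$ be vertex-transitive with gap $\delta\ge1$.
We must show that $d<15^4\delta^4$, so we may assume $D>8\delta$.

Every automorphism commutes with $Y$ and $C$, so $YC^j$ has constant diagonal.
Thus $\tr(YC^j)=nf_j$ for integers $f_j$, with $f_0=1$ and $0\le f_j\le2\delta^j$ by \eqref{eq:diag}.
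Define power series with integer coefficients
\[
 F(w)=\sum_{j\ge0}\binom{2j}{j}f_j(-\eps w)^j,\qquad
 H(w)=\sum_{j\ge0}\binom{2j}{j}(-\eps\delta w)^j.
\]
Both converge for $|w|<1/(4\delta)$, and Proposition \ref{prop:trace} reads
\[
 t\sqrt D=nF(1/D)-(2d+1)H(1/D).
\]
Now $16n=D^2+6D+25-16\eps\delta$ and $16(2d+1)=8(D+5)$.
Therefore
\begin{equation}\label{eq:G}
 16t\sqrt D=D^2G(1/D),
\end{equation}
where
\[
 G(w)=\bigl(1+6w+(25-16\eps\delta)w^2\bigr)F(w)-8w(1+5w)H(w).
\]

The coefficient $\binom{2j}{j}$ is even for $j\ge1$.
Hence $G\equiv1+w^2$ and $G^2\equiv1+w^4$ modulo $2$, coefficient by coefficient.
Write $G(w)^2=\sum_jh_jw^j$, so that $h_0=1$ and $h_1,h_2,h_3$ are even.
Squaring \eqref{eq:G} gives
\[
 256t^2=D^3+h_1D^2+h_2D+h_3+R,\qquad R=\sum_{j\ge4}h_jD^{3-j}.
\]
Since $D$ is odd, $R$ is an odd integer.
In particular, $|R|\ge1$.

On the circle $|w|=1/(8\delta)$ we have $|F(w)|\le2\sqrt2-1$ and $|H(w)|\le\sqrt2$.
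Consequently
\[
 |G(w)|\le\Bigl(1+\frac34+\frac{41}{64}\Bigr)(2\sqrt2-1)+\frac{13}{8}\sqrt2<\sqrt{45}.
\]
Cauchy's estimate gives $|h_j|\le45(8\delta)^j$, and hence
\[
 1\le|R|\le\frac{45(8\delta)^4}{D-8\delta}.
\]
Thus $4d-3\le184320\,\delta^4+8\delta$.
It follows that $d<46083\,\delta^4<15^4\delta^4$, and Theorem \ref{thm:transitive} is proved.

\begin{remark}
The proof uses only that every power of $A$ has constant diagonal, so it applies to all walk-regular graphs.
For $\delta=0$ the same calculation gives $G=1-2w-15w^2$ and $R=225/D$.
The integrality of $R$ is then the divisibility that produces the degree $57$, for which $D=225$.
\end{remark}

\section{No graphs of defect or excess two}\label{sec:two}

In this section we prove Theorem \ref{thm:two}.
By Section \ref{sec:known}, a counterexample is regular.
So assume that $\delta=2$ and $d\ge10^9$.
Then \eqref{eq:mixing} holds with $\lambda$ replaced by the larger number $\sqrt d+1$.

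The matrix $C$ is the adjacency matrix of a disjoint union of cycles, where a double edge counts as a cycle of length two.
In this section the word \emph{cycle} always refers to these, while adjacency always refers to $\Gamma$.
Orient each cycle, and let $\pi$ be the permutation of $V$ that moves every vertex one step forward.
By \eqref{eq:C}:
\begin{quote}
$(*)$\quad distinct vertices $u,v$ have at most three common neighbours, and at most one unless $v=\pi^{\pm1}u$.
\end{quote}
The decomposition into cycles is the starting point of \cite{Kovacs,MNP,CondeGimbert}, and the case of a single cycle is treated in \cite{Fajtlowicz,DelormePV}.
The permutation $\pi$ need not be an automorphism, but the next lemma is a sufficient substitute.

\subsection{Rotating an edge}

An \emph{arc} is an ordered pair of adjacent vertices.
Call an arc $(u,v)$ \emph{direct} if $\pi^ju\sim\pi^jv$ for all $j\in\Z$.

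\begin{lemma}\label{lem:wave}
If the arc $(u,v)$ is not direct, then $\pi^ju\sim\pi^{-j}v$ for all $j\in\Z$, and the arc $(\pi u,\pi^{-1}v)$ is not direct either.
\end{lemma}

\begin{proof}
The equation $CA=AC$ says that, for all vertices $x,x'$,
\[
 A_{\pi x,x'}+A_{\pi^{-1}x,x'}=A_{x,\pi x'}+A_{x,\pi^{-1}x'}.
\]
Put $a(k,l)=A_{\pi^{k+l}u,\,\pi^{k-l}v}$.
Taking $x=\pi^{k+l+1}u$ and $x'=\pi^{k-l}v$ gives
\[
 a(k+1,l+1)+a(k,l)=a(k+1,l)+a(k,l+1).
\]
Since $a(0,0)=1$, it follows that $a(k,l)=a(k,0)+a(0,l)-1$ for all $k,l\in\Z$.
As $(u,v)$ is not direct, $a(k,0)=0$ for some $k$.
For this $k$, the inequality $a(k,l)\ge0$ forces $a(0,l)=1$ for every $l$, which is the first assertion.
For the same $k$ we get $a(k,1)=0$, which is the second.
\end{proof}

Let $\ell\ge2$ be the greatest length of a cycle.
Let $c$ be the number of cycles of length $\ell$, and let $W$ be their union, so that $|W|=c\ell$.
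Write $\omega(\ell)$ for the number of distinct prime divisors of $\ell$.

\begin{lemma}\label{lem:W}
We have $|W|\ge n/2$.
\end{lemma}

\begin{proof}
Let $u\in W$ have a neighbour $v$ on a cycle of length $\ell'<\ell$.
By Lemma \ref{lem:wave}, $\pi^ju\sim v$ for every multiple $j$ of $\ell'$.
The subgroup of $\Z/\ell\Z$ generated by $\ell'$ is non-trivial, so it contains $\ell/p$ for some prime $p\mid\ell$.
Thus $v$ is a common neighbour of the distinct vertices $u$ and $\pi^{\ell/p}u$.
By $(*)$, $u$ has at most $3\omega(\ell)\le3\log_2n$ neighbours outside $W$.
Now \eqref{eq:mixing} gives
\[
 \frac{d|W|}{n}\ge d-3\log_2n-\sqrt d-1\ge\frac d2.\qedhere
\]
\end{proof}

For $j\in\Z/\ell\Z$, let $\alpha_j$ be the number of cycles of length $\ell$ on which $u\sim\pi^ju$ holds for every vertex $u$.
Thus $\alpha_0=0$ and $\alpha_j=\alpha_{-j}$.
These numbers play the part of the displacement counts of an automorphism in \cite{MacajSiran,Ishida}, and we bound them by a similar eigenvalue argument.
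Put
\[
 \kappa=\frac{2(\sqrt d+7)}{d}.
\]

\begin{lemma}\label{lem:alpha}
We have $\alpha_j\le\kappa c$ for every $j$, and $\sum_j\alpha_j\le6c$.
\end{lemma}

\begin{proof}
Let $U_j$ be the union of the cycles counted by $\alpha_j$, and let $u,v\in U_j$ be adjacent.
By Lemma \ref{lem:wave}, $\pi^ju$ is adjacent to $v'=\pi^{\pm j}v$ for at least one choice of sign.
Also $u\sim\pi^ju$ and $v\sim v'$, because $u,v\in U_j$.
So both $v$ and $\pi^ju$ are common neighbours of $u$ and $v'$.
By $(*)$, either $v=\pi^ju$, or $v'=u$, or $v'=\pi^{\pm1}u$.
In every case $v=\pi^iu$ with
\[
 i\in\{j,\ -j,\ j+1,\ j-1,\ -j+1,\ -j-1\}.
\]
Hence the subgraph induced on $U_j$ has maximum degree at most six.
In particular, a cycle is counted by at most six of the $\alpha_j$, which proves the second assertion.
By \eqref{eq:mixing} and Lemma \ref{lem:W},
\[
 \alpha_j\ell=|U_j|\le\frac{(\sqrt d+7)n}{d}\le\kappa|W|=\kappa c\ell.\qedhere
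\]
\end{proof}

\subsection{Traces on cyclotomic eigenspaces}

For an $\ell$-th root of unity $\zeta$, put
\[
 \alpha(\zeta)=\sum_{j\in\Z/\ell\Z}\alpha_j\zeta^j,\qquad \chi(\zeta)=c+2\alpha(\zeta).
\]
Both numbers lie in the real field $\Q(\zeta+\zeta^{-1})$.

\begin{lemma}\label{lem:chi}
Let $\zeta$ be a primitive $\ell$-th root of unity, and put $\eta=\zeta+\zeta^{-1}$.
Then $\chi(\zeta)$ is a rational multiple of $\sqrt{D+4\eps\eta}$.
\end{lemma}

\begin{proof}
Let $M$ be the complex $\eta$-eigenspace of $C$.
It is $Y$-invariant, and it is orthogonal to $\one$ because $\eta\ne2$.
By \eqref{eq:Y}, $Y^2=(D+4\eps\eta)I$ on $M$.
So $\tr(Y\mid M)$ is an integer multiple of $\sqrt{D+4\eps\eta}$, and it suffices to compute this trace.

The eigenvalue $\eta$ occurs on a cycle exactly when the length of the cycle is divisible by $\ell$.
By the maximality of $\ell$, the space $M$ is therefore supported on $W$.
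If $\ell=2$, then $\dim M=c$ and $\tr(Y\mid M)=c-2\alpha_1=\chi(\zeta)$.

Suppose that $\ell\ge3$, and choose a base vertex $u_Z$ on each cycle $Z$ of length $\ell$.
The $2c$ vectors that are supported on one such cycle and given there by $\pi^iu_Z\mapsto\zeta^{\pm i}/\sqrt\ell$ form an orthonormal basis of $M$.
Hence
\[
 \tr(A\mid M)=\frac2\ell\sum_Z\ \sum_{\pi^iu_Z\sim\pi^{i'}u_Z}\zeta^{i'-i},
\]
where the inner sum runs over the arcs inside $Z$.
By Lemma \ref{lem:wave}, the substitution $(i,i')\mapsto(i+1,i'-1)$ permutes the arcs that are not direct.
It multiplies each term by $\zeta^{-2}\ne1$, so these arcs contribute zero.
The direct arcs contribute $2\alpha(\zeta)$.
Thus $\tr(Y\mid M)=2c+4\alpha(\zeta)=2\chi(\zeta)$.
\end{proof}

The next lemma is an instance of the classical principle, going back to Schur and Fekete, that the conjugates of an algebraic integer cannot crowd into a short interval.

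\begin{lemma}\label{lem:signs}
Let $\eta$ be an algebraic integer of degree $r\ge2$ whose conjugates all lie in $[-2,2]$.
Suppose that $y\in\Q(\eta)$ satisfies $y^2=D+4\eps\eta$.
Then more than $r/5$ of the conjugates of $y$ are positive, and more than $r/5$ are negative.
\end{lemma}

\begin{proof}
The number $y$ is an algebraic integer that generates $\Q(\eta)$.
So it has $r$ distinct real conjugates $y_i$, and its discriminant is a non-zero integer.
Hence $\prod_{i<j}|y_i-y_j|\ge1$.

We have $D-8\le y_i^2\le D+8$.
If $y_i$ and $y_j$ have the same sign, then
\[
 |y_i-y_j|=\frac{|y_i^2-y_j^2|}{|y_i+y_j|}\le a:=\frac8{\sqrt{D-8}}.
\]
If they have opposite signs, then $|y_i-y_j|\le b:=2\sqrt{D+8}$.
Since $D>10^9$, we have $a^3b^2<1$.

Let $r_+$ and $r_-$ be the numbers of positive and negative conjugates.
There are $r_+r_-$ pairs with opposite signs, and $S=\binom r2-r_+r_-$ pairs with equal signs.
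From $a^Sb^{r_+r_-}\ge1$ and $\binom r2\ge1$ we get $r_+r_->2S/3$.
This means that
\[
 r_+r_->\frac25\binom r2=\frac{r(r-1)}5.
\]
In particular $1\le r_\pm\le r-1$, and therefore $r_\pm>r/5$.
\end{proof}

\subsection{The irrational case}

Let $\varphi$ be Euler's function, and suppose that $\varphi(\ell)>2$.
We claim that $\chi(\zeta)\le0$ for at least $\varphi(\ell)/5$ of the primitive $\ell$-th roots of unity $\zeta$.

The values of $\chi$ at these roots are Galois conjugates of one another.
If one of them is zero, then all are, and the claim holds.
Otherwise fix a primitive root $\zeta$ and put $\eta=\zeta+\zeta^{-1}$.
By Lemma \ref{lem:chi}, $\chi(\zeta)=qy$ with $q\in\Q\setminus\{0\}$ and $y^2=D+4\eps\eta$, and so $y\in\Q(\eta)$.
The field $\Q(\eta)$ has degree $\varphi(\ell)/2\ge2$, and each of its embeddings corresponds to two primitive roots.
The claim now follows from Lemma \ref{lem:signs}.

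If $\chi(\zeta)\le0$, then $|\alpha(\zeta)|\ge c/2$.
Parseval's identity and Lemma \ref{lem:alpha} give
\[
 \frac{\varphi(\ell)}5\cdot\frac{c^2}4\le\sum_{\zeta^\ell=1}|\alpha(\zeta)|^2=\ell\sum_j\alpha_j^2\le6\kappa\ell c^2.
\]
On the other hand, the $i$-th prime is at least $i+1$, so
\[
 \frac{\ell}{\varphi(\ell)}=\prod_{p\mid\ell}\frac p{p-1}\le\omega(\ell)+1\le1+\log_2n.
\]
Combining the last two displays, we obtain
\[
 \frac{d}{240(\sqrt d+7)}\le1+\log_2(d^2+3).
\]
At $d=10^9$ the left side exceeds $131$ and the right side is less than $61$, and from there on the left side increases faster.
This is a contradiction.

\subsection{The rational case}

We are left with $\ell\in\{2,3,4,6\}$.
Let $\zeta$ be a primitive $\ell$-th root of unity, so that $\eta=\zeta+\zeta^{-1}\in\{-2,-1,0,1\}$.
By Lemma \ref{lem:alpha}, $|\alpha(\zeta)|\le5\kappa c<c/2$.
Hence $\chi(\zeta)$ is a non-zero rational number, and Lemma \ref{lem:chi} shows that $D+4\eps\eta$ is a perfect square.

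Next consider the $2$-eigenspace of $C$, which is spanned by the characteristic vectors of the cycles.
Each cycle contributes at least $1$ to the trace of $Y$ on this space.
There are at least $n/6>2d+1$ cycles.
So the trace of $Y$ on the part of this space orthogonal to $\one$ is a positive integer.
Since $Y^2=(D+8\eps)I$ there, $D+8\eps$ is also a perfect square.

We have found two distinct perfect squares that differ by at most $16$ and are both at least $D-8>64$.
This is impossible, and Theorem \ref{thm:two} is proved.

\begin{corollary}\label{cor:two}
For $d\ge10^9$, a graph of maximum degree $d$ and diameter two has at most $d^2-2$ vertices, and $n(d,5)\ge d^2+4$.
\end{corollary}

\begin{proof}
The gaps $0$ and $1$ are excluded by \cite{HS,EFH,Brown}, and the gap $2$ by Theorem \ref{thm:two}.
\end{proof}

\section{Further applications}\label{sec:applications}

\subsection{The degree of the missing Moore graph}

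\begin{proposition}\label{prop:57}
A $57$-regular graph of girth at least five is either a Moore graph or has at least $3260$ vertices.
\end{proposition}

\begin{proof}
The degree is odd, so $n=3250+\delta$ is even.
By \eqref{eq:parity}, $t$ is odd.
With $D=225$, Proposition \ref{prop:window} gives the following bounds, rounded outwards:
\[
\begin{array}{c|cccc}
 \delta & 2 & 4 & 6 & 8\\ \hline
 t\ge & 209.04 & 209.08 & 209.10 & 209.12\\
 t\le & 209.26 & 209.65 & 210.15 & 210.77
\end{array}
\]
None of these intervals contains an odd integer.
\end{proof}

\subsection{Degrees with rational Moore eigenvalues}

Theorem \ref{thm:girth} does not name the degrees to which it applies, but Corollary \ref{cor:distance} can be checked for any given degree.
Consider the degrees for which a Moore graph would have rational eigenvalues.

\begin{proposition}\label{prop:square}
There is a constant $c_1>0$ such that $n(d,5)\ge d^2+c_1d^{1/3}$ whenever $d=k^2+k+1$ with $k\ge8$.
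\end{proposition}

\begin{proof}
Here $D=y^2$ with $y=2k+1\ge17$, and
\[
 \xi(d)=\frac{y^3-2y}{16}-\frac{15}{16y}.
\]
As $y^3-2y$ is odd, $\|\xi(d)\|\ge\frac1{16}(1-\frac{15}{y})\ge\frac1{136}$.
By Corollary \ref{cor:distance}, either $\delta>d/2$ or $\delta^{3/2}\ge\sqrt d/(136c_0)$.
\end{proof}

The value $k=7$, at which this estimate just fails, gives $d=57$.

\subsection{Triangle-free graphs of diameter two}

\begin{proposition}\label{prop:trianglefree}
Let $\psi(d)\to\infty$.
For all $d$ outside a set of density zero, every triangle-free graph of maximum degree $d$ and diameter two has at most $d^2+1-d^{1/4}/\psi(d)$ vertices.
\end{proposition}

\begin{proof}
We may assume that the defect is at most $d/2$, so that the graph is regular.
Suppose for the moment that it has $T$ triangles.
For adjacent $u,v$ we have $C_{uv}=(A^2)_{uv}$, and so $\tr(YC)=2\tr(A^3)=12T$.
Bounding the terms with $j\ge2$ in \eqref{eq:trace} by means of \eqref{eq:diag}, we obtain
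\begin{equation}\label{eq:triangles}
 t=\xi(d)-\frac{24T}{D^{3/2}}+O\Bigl(\frac{\delta^2}{\sqrt d}\Bigr).
\end{equation}
If $T=0$, then $\|\xi(d)\|=O(\delta^2/\sqrt d)$.
As in the proof of Theorem \ref{thm:girth}, Lemma \ref{lem:equi} shows that such a graph of defect at most $E$ exists for only $O(E^2X^{1/2}+X^{5/6})$ degrees $d\le X$.
Take $E=aX^{1/4}$ and let $a$ tend to zero.
\end{proof}

The triangle term in \eqref{eq:triangles} is the only obstacle to extending this proposition to all graphs of diameter two.
It would be enough to show that graphs of defect $o(d^{1/4})$ have $o(d^{3/2})$ triangles, but we have no proof of this.

\end{document}
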